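\documentclass{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\begin{document}

\title{Weakly Chained Boundaries and Property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a condition on distance sinks that is necessary and sufficient for a proper, one-ended, geodesically complete CAT(0) space to have weakly chained boundary, or equivalently to be semistable at infinity. We also show that an $\ell^{p}$ gap for the coboundary operator in degrees $0$ and $1$ implies semistability, with no assumption about extending geodesics. The same method proves that every finitely presented group with Kazhdan's property (T) is semistable at infinity.
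\end{abstract}

\section{Introduction}

A one-ended space is \textit{semistable at infinity} if any two proper rays in it are properly homotopic. A one-ended finitely presented group is semistable at infinity if the universal cover of a finite presentation complex is. The conjecture that all finitely presented groups are semistable goes back to Mihalik (\cite{M83}), and it is open even for CAT(0) groups. It is known for hyperbolic groups (\cite{BM}, \cite{Bow}, \cite{Sw}), many relatively hyperbolic groups (\cite{MS}), cubulated groups (\cite{She}), and groups with an infinite, finitely generated, subcommensurated subgroup of infinite index (\cite{M16}). See \cite{Man} for a recent account. In this paper we prove it for Kazhdan groups, and we give two new criteria for CAT(0) spaces.

Let $X$ be a proper, one-ended CAT(0) space. Geoghegan-Swenson (\cite{GS}, Theorem 3.1) proved that $X$ is semistable at infinity exactly when $\partial X$ is pointed $1$-movable. Plaut (\cite{PWC}), using \cite{BDLM}, proved that a continuum is pointed $1$-movable exactly when it is \textit{weakly chained}. We use these equivalences freely, and we will not need the definition of either property.

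Fix $x_{0}\in X$, put $\rho(x):=d(x_{0},x)$, and let $\Sigma(t)$ be the sphere $\{\rho=t\}$. A \textit{sink} in $\Sigma(t)$ is a pair of distinct points at which the restriction of $d$ to $\Sigma(t)\times\Sigma(t)$ has a local minimum. The criterion of \cite{PWC} (see also \cite{PCAT}, Theorem 1) applies when $X$ is geodesically complete. It asks for a constant $K$ and a positive function $\iota$, with positive limits from the right, such that for all large $t$ every sink $(x,y)$ in $\Sigma(t)$ with $d(x,y)<\iota(t)$ is joined by a curve that stays within $K$ of $x$ and $y$ and avoids the open ball $B(x_{0},t)$. The conclusion is that $\partial X$ is weakly chained. Our first theorem removes $\iota$ and $K$, tests only sinks of a special kind, and has a converse.

\begin{definition}
A fork of height $T>0$ is a pair of geodesic rays $\alpha,\beta$ from $x_{0}$ with $\alpha(T)=\beta(T)=:p$ such that, for every $s>0$, the points $\alpha(T+s)$ and $\beta(T+s)$ have distance $2s$ and form a sink in $\Sigma(T+s)$. We call $p$ the vertex, and the restrictions of $\alpha,\beta$ to $[T,\infty)$ the prongs. For $R<T$, the fork closes outside $R$ if the prongs may be joined by a curve $c$ in $\{\rho>T\}$ such that the loop formed by $c$ and initial segments of the prongs is null-homotopic in $\{\rho>R\}$.
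\end{definition}

\begin{theorem}
\label{fork}Let $X$ be a proper, one-ended, geodesically complete CAT(0) space. Then $\partial X$ is weakly chained if and only if, for every $R>0$, all sufficiently high forks close outside $R$.
\end{theorem}

Balls are convex, so the condition on the loop is automatic when $c$ lies in $B(p,T-R)$. Hence the constant $K$ may be replaced by any function $K(T)$ with $T-K(T)\rightarrow\infty$. To recover Plaut's criterion, take a high fork, choose $s<1$ with $2s<\iota(T+s)$, and use the curve provided for the sink $(\alpha(T+s),\beta(T+s))$. Example \ref{wedge} shows that Theorem \ref{fork} is strictly more general, and Corollary \ref{directions} gives an infinitesimal condition that does not require the local cones of \cite{PCAT}.

A CAT(0) space with a cocompact group action need not be geodesically complete, and its spheres may be hard to understand. Our second criterion involves neither extensions of geodesics nor spheres. Let $\Gamma$ be an infinite, connected, simple graph of bounded degree. A $0$-cochain is a real function on the vertices, and a $1$-cochain is an antisymmetric real function on ordered pairs of adjacent vertices. Put $\delta u(x,y):=u(y)-u(x)$, and $\delta c(x,y,z):=c(x,y)+c(y,z)+c(z,x)$ when $x,y,z$ are mutually adjacent. Norms are taken over ordered tuples.

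\begin{definition}
\label{gapdef}Let $1\leq p<\infty$. We say that $\Gamma$ has an $\ell^{p}$ gap if there is a constant $C$ such that
\begin{align}
\Vert u\Vert_{p}  &  \leq C\Vert\delta u\Vert_{p},\label{gap0}\\
\inf_{u}\Vert c-\delta u\Vert_{p}  &  \leq C\Vert\delta c\Vert_{p},\label{gap1}
\end{align}
where $u$ and $c$ range over finitely supported $0$-cochains and $1$-cochains.
\end{definition}

For $p=2$ this says that $0$ is not in the spectrum of the Laplacian in degrees $0$ and $1$. For $p=1$ it is a pair of linear cofilling inequalities. For a Cayley graph, (\ref{gap0}) is non-amenability.

\begin{theorem}
\label{gap}Let $X$ be a proper, one-ended CAT(0) space that is quasi-isometric to a graph with an $\ell^{p}$ gap for some $p\in\lbrack1,\infty)$. Then $X$ is semistable at infinity, and so $\partial X$ is weakly chained.
\end{theorem}

For groups with a fixed point property, the method needs no curvature assumption at all.

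\begin{theorem}
\label{T}Every infinite, finitely presented group $G$ with property (T) is semistable at infinity. In particular, $H^{2}(G,\mathbb{Z}G)$ is free abelian, and if $G$ acts properly and cocompactly by isometries on a proper CAT(0) space $X$ then $\partial X$ is weakly chained.
\end{theorem}

The statement about $H^{2}$ follows from semistability by \cite{GM}. To our knowledge all three statements are new, also for CAT(0) groups. Note that infinite Kazhdan groups neither split nor are cubulated, so the combination theorems and cubical methods in the literature do not reach them.

We will prove more than Theorem \ref{T}. Say that an orthogonal representation of $G$ has a \textit{hereditary gap} if no non-amenable subgroup of $G$ has almost invariant vectors.

\begin{theorem}
\label{main}Let $G$ be a finitely presented, non-amenable group. Suppose that $G$ has a fixed point in every affine isometric action on a real Hilbert space whose linear part has a hereditary gap. Then $G$ is one-ended and semistable at infinity.
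\end{theorem}

\begin{corollary}
\label{chain}Let $G$ be finitely presented, with subgroups $H_{0}\subset\cdots\subset H_{n}=G$. Suppose that $H_{0}$ is non-amenable and each $H_{i+1}$ is generated by elements $g$ for which $gH_{i}g^{-1}\cap H_{i}$ is non-amenable (for example, $H_{i}$ is normal in $H_{i+1}$). If the pair $(G,H_{0})$ has property (T), or if the centralizer of $H_{0}$ is non-amenable, then $G$ is one-ended and semistable at infinity.
\end{corollary}

In contrast to \cite{M16}, the subgroups need not be finitely generated or commensurated. Theorem \ref{T} is the case $H_{0}=G$.

The idea behind Theorems \ref{gap} and \ref{main} is the following. Semistability fails when sections of covering spaces, given near infinity, cannot be extended inward to a uniform radius. We extend such a section with as few defective edges as possible. The covering may have any number of sheets, but the number of defects in a given ball is bounded independently of the covering. A gap forces the number of defects outside a ball to decay geometrically with the radius, and since this number is an integer it must vanish at a uniform radius.

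Several ingredients are borrowed. Minimizing the size of a cut is in the spirit of Dunwoody's tracks (\cite{D}), and the decay argument is a discrete form of Widman's hole filling (\cite{W}). The construction of a limit affine action follows Mok, Korevaar-Schoen and Shalom (\cite{Mok}, \cite{KS}, \cite{Sha}). The treatment of centralizers is Popa's spectral gap argument (\cite{Po}), and the slowly varying cutoffs in Section \ref{sectors} are the usual localization device of spectral theory. Pushing loops outward through spheres, as in Theorem \ref{fork}, appears in \cite{BM}, \cite{GS} and \cite{PWC}.

We do not prove that every CAT(0) group is semistable. Geoghegan-Swenson showed that a one-ended counterexample must have rank one and a weak cut point in its boundary (\cite{GS}). Our results add that it has no $\ell^{p}$ gap for any $p$, and that it has an unbounded affine action on a Hilbert space whose linear part has a hereditary gap.

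\section{Background}

We use \cite{BH} for CAT(0) spaces, \cite{Geo} for topology at infinity and \cite{BHV} for property (T).

Let $W$ be a one-ended space of one of two kinds. If $W$ is a proper CAT(0) space, let $Y_{t}$ be the unbounded component of $\{\rho>t\}$. If $W$ is a connected, locally finite simplicial complex, let $Y_{t}$ be the unbounded component of the subcomplex spanned by the vertices at edge distance at least $t$ from a base vertex. In both cases the sets $Y_{t}$ have bounded complements and form a basis of neighborhoods of infinity. Fix a proper ray $\omega$ with $\omega([t,\infty))\subset Y_{t}$ for all $t$. For a given $R$ and $t\geq R$, let $\Lambda_{t}$ be the image of $\pi_{1}(Y_{t},\omega(t))$ in $\pi_{1}(Y_{R},\omega(R))$, moving the basepoint along $\omega$. Then $W$ is semistable at infinity if and only if, for every $R$, the decreasing family $\Lambda_{t}$ is eventually constant (\cite{Geo}, Section 16.1).

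A finitely presented group has a finite symmetric generating set $S$, with $1\notin S$, such that filling all triangles in its Cayley graph gives a simply connected complex. The group is semistable if and only if this complex is. If the group acts properly and cocompactly by isometries on a proper CAT(0) space, it is semistable if and only if that space is (see \cite{Geo}, Section 18.2, and \cite{GS}, Section 4).

``Near infinity'' will mean outside some bounded set, and sections of covering maps are continuous.

\begin{lemma}
\label{cover}Suppose that for every $R$ there is some $R^{\prime}\geq R$ with the following property: for every connected covering $Z\rightarrow Y_{R}$, every section defined near infinity agrees near infinity with a section over $Y_{R^{\prime}}$. Then $W$ is semistable at infinity.
\end{lemma}

\begin{proof}
Let $t\geq R^{\prime}$, let $Z$ be the covering corresponding to $\Lambda_{t}$, and let $\widetilde{\omega}$ be the lift of $\omega|_{[R,\infty)}$ at its basepoint. By the lifting criterion there is a section $\sigma$ over $Y_{t}$ with $\sigma\circ\omega=\widetilde{\omega}$ on $[t,\infty)$. Let $\sigma^{\prime}$ be a section over $Y_{R^{\prime}}$ that agrees with $\sigma$ near infinity. By uniqueness of lifts, $\sigma^{\prime}\circ\omega=\widetilde{\omega}$ on $[R^{\prime},\infty)$. So every loop in $Y_{R^{\prime}}$ at $\omega(R^{\prime})$ lifts to a loop at $\widetilde{\omega}(R^{\prime})$. That is, $\Lambda_{R^{\prime}}\subset\Lambda_{t}$.
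\end{proof}

We need two more classical facts. The first is Kesten's theorem (\cite{K}): a subgroup $H$ of $G$ is non-amenable if and only if it carries a finitely supported symmetric probability measure $\nu$ whose convolution operator on $\ell^{2}(G)$ has norm $\Vert\nu\Vert<1$. It follows that the regular representation has a hereditary gap, and that the Cayley graph of a finitely generated non-amenable group satisfies (\ref{gap0}) with $p=2$. The second is Delorme's theorem: if the pair $(G,H)$ has property (T), then $H$ has a fixed point in every affine isometric action of $G$ on a real Hilbert space (\cite{BHV}, Section 2.12, and \cite{J}). Recall also that infinite groups with property (T) are non-amenable.

\section{Forks}

\begin{proof}[Proof of Theorem \ref{fork}]
Geodesics from $x_{0}$ extend to rays, so every component of $\{\rho>t\}$ is unbounded, and hence $Y_{t}=\{\rho>t\}$. Fix $R>0$ and let $q:Z\rightarrow Y_{R}$ be the universal covering, with the lifted length metric. Write $\rho$ also for $\rho\circ q$, and put $Z_{t}:=q^{-1}(Y_{t})$ for $t\geq R$. The components of $Z_{t}$ are open, and they correspond to the cosets of $\Lambda_{t}$, compatibly with inclusions. Therefore $\Lambda_{t}=\Lambda_{R^{\prime}}$ for $t\geq R^{\prime}$ exactly when distinct components of $Z_{t}$ lie in distinct components of $Z_{R^{\prime}}$. Given a fork of height $T>R$, lift both prongs at one lift of the vertex. The fork closes outside $R$ exactly when the two lifts, with their common initial point removed, lie in the same component of $Z_{T}$.

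Suppose $X$ is semistable, and choose $R^{\prime}$ beyond which $\Lambda_{t}$ is constant. If $T>R^{\prime}$, the lifted prongs lie in the same component of $Z_{R^{\prime}}$, because they meet. Hence they lie in the same component of $Z_{T}$, and the fork closes.

Conversely, choose $R^{\prime}>R$ such that all forks of height greater than $R^{\prime}$ close outside $R$. Suppose that points $z,w$ in different components of some $Z_{t_{1}}$ lie in the same component of $Z_{R^{\prime}}$. Since paths are compact, the set of $t\in\lbrack R^{\prime},t_{1}]$ such that $z,w$ lie in the same component of $Z_{t}$ has the form $[R^{\prime},T)$ with $R^{\prime}<T\leq t_{1}$.

For small $\varepsilon>0$, join $z$ to $w$ in $Z_{T-\varepsilon}$ by a finite chain with steps shorter than $\varepsilon$. Move each point of the chain that is not in $Z_{T}$ outward a distance $\varepsilon$, along the lift of a ray from $x_{0}$. The result is a chain in $Z_{T}$ with steps shorter than $3\varepsilon$, and two of its consecutive points must lie in different components. So there are $z_{n},w_{n}$ in different components of $Z_{T}$ with $d(z_{n},w_{n})\rightarrow0$. Every path between them leaves $Z_{T}$, and so $\rho(z_{n})\rightarrow T$. Applying deck transformations and taking a subsequence, we may assume that $z_{n}$ and $w_{n}$ converge to a point $\widetilde{p}$ over some $p\in\Sigma(T)$.

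Take rays $\alpha_{n},\beta_{n}$ from $x_{0}$ through $q(z_{n}),q(w_{n})$. We may assume that they converge to rays $\alpha,\beta$, which pass through $p$. Let $\widetilde{\alpha},\widetilde{\beta}$ be the lifts at $\widetilde{p}$ of their restrictions to $[T,\infty)$. The outward lift of $\alpha_{n}$ at $z_{n}$ stays in the component of $z_{n}$, and its value at $T+1$ converges to $\widetilde{\alpha}(T+1)$. The same holds for $\beta_{n}$. Since components are open, $\widetilde{\alpha}((T,\infty))$ and $\widetilde{\beta}((T,\infty))$ lie in different components of $Z_{T}$.

We will have a contradiction once we show that $\alpha,\beta$ is a fork. Put $x:=\alpha(T+s)$ and $y:=\beta(T+s)$. For small $s$, these points lie in a convex ball about $p$ contained in $Y_{R}$. So $[x,y]$ lifts to a path from $\widetilde{\alpha}(T+s)$ to $\widetilde{\beta}(T+s)$, and it must contain a point with $\rho\leq T$. This gives $d(x,y)\geq2s$. Therefore the union of the two prongs is a local geodesic, hence a geodesic line, and $d(x,y)=2s$ for every $s>0$. Finally, fix any $s>0$ and let $x^{\prime},y^{\prime}\in\Sigma(T+s)$ be close to $x,y$. Then $[x^{\prime},y^{\prime}]$ is uniformly close to $[x,y]$, so it too has a lift joining different components of $Z_{T}$. It therefore contains a point with $\rho\leq T$, and $d(x^{\prime},y^{\prime})\geq2s$. That is, $(x,y)$ is a sink.
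\end{proof}

\begin{corollary}
\label{directions}Let $X$ be as in Theorem \ref{fork}. For $p\neq x_{0}$ let $v_{p}$ be the direction of $[p,x_{0}]$ in the space of directions $S_{p}$. Suppose that for all $p$ outside a compact set, the directions at angle $\pi$ from $v_{p}$ lie in a single path component of $\{v\in S_{p}:\angle(v,v_{p})>\frac{\pi}{2}\}$. Then $\partial X$ is weakly chained.
\end{corollary}

\begin{proof}
Consider a high fork, with vertex $p$ and height $T$. The directions of its prongs are joined by a path on which $\angle(\cdot,v_{p})\geq\frac{\pi}{2}+2\varepsilon$ for some $\varepsilon>0$. Hence there are geodesics $\gamma_{0},...,\gamma_{n}$ from $p$, the first and last being the prongs, that make angle at least $\frac{\pi}{2}+\varepsilon$ with $v_{p}$ and satisfy $\angle(\gamma_{i},\gamma_{i+1})<\sin\varepsilon$. The CAT(0) law of cosines gives $\rho(\gamma_{i}(s))\geq T+s\sin\varepsilon$. For small $s$ we also have $d(\gamma_{i}(s),\gamma_{i+1}(s))<s\sin\varepsilon$. So the broken geodesic through the points $\gamma_{i}(s)$ lies in $\{\rho>T\}\cap B(p,1)$, and the fork closes outside every $R<T-1$.
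\end{proof}

\begin{example}
\label{wedge}For $n\geq1$ let $L_{n}$ be the broken line $u=n-|v|$ in the $(u,v)$-plane, with corner $p_{n}=(n,0)$. Form $X$ by attaching along each $L_{n}$ a Euclidean sector of angle $\frac{3\pi}{2}$. The link at $p_{n}$ is a theta graph with edges of lengths $\frac{\pi}{2},\frac{3\pi}{2},\frac{3\pi}{2}$, and $X$ is a proper, one-ended, geodesically complete CAT(0) space. Its boundary is a circle with arcs attached. This is path connected, so $X$ is semistable (\cite{GS}, Section 3).

Let $x_{0}$ be the origin. Consider the positive $u$-axis and the ray that leaves it at $p_{n}$ to bisect the attached sector. These form a fork, because $\rho\leq n$ on $L_{n}$ near $p_{n}$. A curve joining the prongs in $\{\rho>n\}$ must cross $L_{n}$ at distance more than $\sqrt{2}\,n$ from $p_{n}$. Hence no constant $K$ satisfies the criterion of \cite{PWC} at $x_{0}$.
\end{example}

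\section{Minimal sections}

In this section $\Gamma$ is an infinite, connected, simple graph with vertex set $V$ and degrees at most $D$. We fix $p\in\lbrack1,\infty)$ and assume only the inequality (\ref{gap0}). Let $|x|$ be the distance from $x$ to a base vertex, and put $V_{t}:=\{x:|x|\geq t\}$. All radii are integers.

A \textit{local system} $Z$ over $V_{a}$ consists of non-empty sets $Z_{x}$ for $x\in V_{a}$, together with bijections $T_{xy}=T_{yx}^{-1}:Z_{y}\rightarrow Z_{x}$ for adjacent $x,y\in V_{a}$. It is \textit{trivial over} $U\subset V_{a}$ if the sets $Z_{x}$, $x\in U$, can be identified with a single set so that $T_{xy}$ is the identity for all adjacent $x,y\in U$. A \textit{flat section} over $U$ is a choice of $\sigma(x)\in Z_{x}$ for $x\in U$ such that $T_{xy}\sigma(y)=\sigma(x)$ for all adjacent $x,y\in U$.

Let $\mathbb{R}[Z_{x}]$ be the vector space with basis $Z_{x}$, with the $\ell^{p}$ norm. Each $T_{xy}$ extends to a linear isometry. A \textit{field} $v$ assigns to each $x\in V_{a}$ a vector $v(x)\in\mathbb{R}[Z_{x}]$. For $t>a$ we define
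\[
\delta v(x,y):=T_{xy}v(y)-v(x),\qquad E_{t}(v):=\sum_{x\in V_{t}}\sum_{y\sim x}\Vert\delta v(x,y)\Vert^{p}.
\]
A \textit{partial section} is a field $f$ with $f(x)\in Q_{x}:=Z_{x}\cup\{0\}$ for all $x$. For a partial section, each term $\Vert\delta f(x,y)\Vert^{p}$ is $0$, $1$ or $2$, whatever the size of the fibers.

\begin{proposition}
\label{alt}There is a constant $A$, depending only on $\Gamma$ and $p$, such that for every family $\mathcal{Z}$ of local systems over $V_{a}$, at least one of the following holds.

\begin{enumerate}
\item[(I)] There is some $b\geq a$ such that, for all $Z\in\mathcal{Z}$, every flat section defined near infinity agrees near infinity with a flat section over $V_{b}$.

\item[(II)] For every integer $N>a$ there are $Z\in\mathcal{Z}$, $t\geq N$ and a partial section $f$ of $Z$ such that $\delta f$ is finitely supported, $m:=E_{t}(f)>0$,
\begin{equation}
E_{t}(f)-E_{t+N}(f)\leq m/N, \label{thin}
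\end{equation}
and every field $v$ for which $v-f$ has finite support contained in $V_{t+1}$ satisfies
\begin{equation}
E_{t}(v)\geq m/A. \label{quasi}
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z\in\mathcal{Z}$ and let $\sigma$ be a flat section defined near infinity. There are partial sections that agree with $\sigma$ near infinity, for example the extension of $\sigma$ by zero. For each of them, the sum of $\Vert\delta f(x,y)\Vert^{p}$ over all ordered edges in $V_{a}$ is a non-negative integer. Choose $f$ to minimize this sum, and put $m(t):=E_{t}(f)$.

We first show that (\ref{quasi}) holds for every $t>a$. Given $v$, let $f^{\prime}(x)$ be a point of $Q_{x}$ nearest to $v(x)$. It exists because $v(x)$ has finitely many non-zero coordinates. Then $f^{\prime}$ is a partial section that agrees with $f$ near infinity and wherever $|x|\leq t$. So minimality gives $m(t)\leq E_{t}(f^{\prime})$.

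Put $w(x):=\Vert v(x)-f^{\prime}(x)\Vert$, extended by zero to $V$. This real function has finite support contained in $V_{t+1}$. Since $w(x)$ is the distance from $v(x)$ to $Q_{x}$ and $T_{xy}Q_{y}=Q_{x}$, we have $|w(x)-w(y)|\leq\Vert\delta v(x,y)\Vert$. By (\ref{gap0}), $\Vert w\Vert_{p}\leq CE_{t}(v)^{1/p}$. Also
\[
\Vert\delta f^{\prime}(x,y)\Vert\leq\Vert\delta v(x,y)\Vert+w(x)+w(y).
\]
Minkowski's inequality now gives $E_{t}(f^{\prime})\leq AE_{t}(v)$ with $A:=(1+2CD^{1/p})^{p}$. This proves (\ref{quasi}).

Now suppose that (II) fails for some $N$. Then for every $t\geq N$, either $m(t)=0$ or (\ref{thin}) is false. In both cases
\begin{equation}
m(t)\leq N\left(  m(t)-m(t+N)\right)  . \label{decay}
\end{equation}
Each ordered edge contributes at most $2$ to $m(t)$, so (\ref{decay}) with $t=N$ gives
\[
m(N)\leq2ND\cdot\#\{x:|x|<2N\}.
\]
Moreover, (\ref{decay}) says that $m(t+N)\leq(1-\frac{1}{N})m(t)$. Since $m$ takes integer values, $m(b_{0})=0$ for some $b_{0}$ depending only on $\Gamma$ and $N$.

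Thus $\delta f=0$ on all edges in $V_{b_{0}}$. Every infinite component of $V_{b_{0}}$ contains vertices at which $f=\sigma$, so $f$ is nowhere zero on such a component and is a flat section there. As $V_{b_{0}}$ has only finitely many components, its finite components miss $V_{b}$ for some $b\geq b_{0}$. This $b$ is independent of $Z$ and $\sigma$, and (I) holds.
\end{proof}

\section{Fixed point properties}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma$ be a Cayley graph of $G$, with edges $(x,xs)$ for $s\in S$, such that the complex $W$ obtained by filling its triangles is simply connected. Take $1$ as the base vertex and $p=2$.

If $G$ had more than one end, there would be an infinite set $B\subset G$ with infinite complement and finite edge boundary. The right regular action on the affine space $1_{B}+\ell^{2}(G)$ would then have no fixed point, because this space contains no constant function. This contradicts the hypothesis, so $G$ is one-ended.

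Fix $R$ and choose $a$ with $V_{a}\subset Y_{R}$. Each connected covering of $Y_{R}$ gives a local system over $V_{a}$, by taking fibers and lifting edges. Let $\mathcal{Z}$ be the family of these local systems. A flat section over $V_{b}$ extends over the edges and triangles spanned by $V_{b}$. So if (I) of Proposition \ref{alt} holds for every $R$, Lemma \ref{cover} finishes the proof. We assume that (II) holds for some $R$ and derive a contradiction.

Denote the data in (II) by $Z_{N},t_{N},f_{N},m_{N}$. Put
\[
r_{N}:=t_{N}+\lfloor N/2\rfloor,\qquad e_{N}(x):=\sum_{y\sim x}\Vert\delta f_{N}(x,y)\Vert^{2}.
\]
The sum of $e_{N}$ over $V_{t_{N}}$ is $m_{N}$, and by (\ref{thin}) its sum over $\{t_{N}\leq|x|<t_{N}+N\}$ is $o(m_{N})$ as $N\rightarrow\infty$.

\smallskip\textit{Step 1: The group ring acts on fields far from the base vertex.} For every $\ell$ there is some $n$ such that every edge loop in a ball $B(x,\ell)$ is null-homotopic in the subcomplex spanned by $B(x,n)$. By homogeneity, $n$ is independent of $x$. Hence every $Z\in\mathcal{Z}$ is trivial over $B(x,\ell)$ when $|x|\geq a+n$. For $\xi=\sum\xi_{g}g\in\mathbb{R}G$ and a field $v$, we may therefore define
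\[
(\xi v)(x):=\sum_{g}\xi_{g}\,v(xg)\in\mathbb{R}[Z_{x}],
\]
where $v(xg)$ is carried to $x$ along a geodesic. When $|x|$ is sufficiently large, depending only on $\xi$ and $\eta$, the choice of geodesics is irrelevant and $(\xi(\eta v))(x)=((\xi\eta)v)(x)$.

Let $I\subset\mathbb{R}G$ be the ideal of elements whose coefficients sum to zero. Suppose that $\xi\in I$ is supported in $B(1,\ell)$. Writing $\xi=\sum\xi_{g}(g-1)$ and telescoping along geodesics, we get
\[
\Vert(\xi f_{N})(x)\Vert^{2}\leq C_{\xi}\sum_{y\in B(x,\ell)}e_{N}(y)
\]
for large $N$ and $x\in V_{t_{N}}$, with $C_{\xi}$ independent of $N$. In particular, $\xi f_{N}$ vanishes near infinity, and for every fixed $k$,
\begin{equation}
\sum_{|x|\geq r_{N}}\Vert(\xi f_{N})(x)\Vert^{2}=O(m_{N}),\qquad\sum_{r_{N}-k\leq|x|\leq r_{N}+k}\Vert(\xi f_{N})(x)\Vert^{2}=o(m_{N}). \label{sums}
\end{equation}

\smallskip\textit{Step 2: A limit action.} The vector space $I$ has countable dimension. By (\ref{sums}) we may pass to a subsequence along which
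\[
\langle\xi,\eta\rangle:=\lim_{N}\frac{1}{m_{N}}\sum_{x\in V_{r_{N}}}\left\langle (\xi f_{N})(x),(\eta f_{N})(x)\right\rangle
\]
exists for all $\xi,\eta\in I$. This is a positive semidefinite symmetric bilinear form. Replacing $\xi,\eta$ by $g\xi,g\eta$ has the effect of summing over $V_{r_{N}}g$ instead of $V_{r_{N}}$. These two sets differ only within distance $|g|$ of the sphere of radius $r_{N}$, so (\ref{sums}) shows that the form is invariant under left multiplication.

Let $\mathcal{H}$ be the Hilbert space obtained from $I$ by dividing out null vectors and completing. Left multiplication defines an orthogonal representation $\pi$ on $\mathcal{H}$, and
\[
g\cdot\zeta:=\pi(g)\zeta+(g-1)
\]
is an affine isometric action with linear part $\pi$.

\smallskip\textit{Step 3: $\pi$ has a hereditary gap.} Fix $\xi\in I$. Put $F_{N}(x):=\Vert(\xi f_{N})(x)\Vert$ for $x\in V_{r_{N}}$, and $F_{N}(x):=0$ otherwise. Then $\Vert F_{N}\Vert_{2}^{2}/m_{N}\rightarrow\Vert\xi\Vert^{2}$. Let $\nu$ be a finitely supported symmetric probability measure on $G$. Applying Cauchy-Schwarz in each fiber, and (\ref{sums}) to the terms with $xg\notin V_{r_{N}}$, we find
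\[
\langle\pi(\nu)\xi,\xi\rangle\leq\limsup_{N}\frac{1}{m_{N}}\sum_{g}\nu(g)\sum_{x\in G}F_{N}(xg)F_{N}(x)\leq\Vert\nu\Vert\,\Vert\xi\Vert^{2}.
\]
By density this holds for all vectors in $\mathcal{H}$. Every non-amenable subgroup carries some $\nu$ with $\Vert\nu\Vert<1$, and therefore has no almost invariant vectors.

\smallskip\textit{Step 4: Averaging.} By hypothesis, the affine action has a fixed point. Its nearest point in the closed convex hull of the orbit $G\cdot0=\{g-1:g\in G\}$ is also fixed. A convex combination of points of this orbit has the form $\mu-1$, where $\mu$ is a finitely supported probability measure, and $s\cdot(\mu-1)-(\mu-1)=(s-1)\mu$. So we may choose $\mu$ with
\begin{equation}
\sum_{s\in S}\Vert(s-1)\mu\Vert^{2}<\frac{1}{A}. \label{small}
\end{equation}
For large $N$, define a field $v_{N}$ by $v_{N}(x):=f_{N}(x)$ if $|x|<r_{N}$ and $v_{N}(x):=(\mu f_{N})(x)$ if $|x|\geq r_{N}$. Since $\mu-1\in I$, the difference $v_{N}-f_{N}$ has finite support contained in $V_{t_{N}+1}$.

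If $|x|>r_{N}$ then $\delta v_{N}(x,xs)=((s-1)\mu f_{N})(x)$. For $t_{N}\leq|x|\leq r_{N}$ we use
\[
\Vert\delta v_{N}(x,y)\Vert\leq\Vert\delta f_{N}(x,y)\Vert+\Vert(v_{N}-f_{N})(x)\Vert+\Vert(v_{N}-f_{N})(y)\Vert.
\]
By (\ref{thin}), and by (\ref{sums}) with $\xi=\mu-1$, these terms contribute $o(m_{N})$ to $E_{t_{N}}(v_{N})$. Hence $E_{t_{N}}(v_{N})/m_{N}$ converges to the left side of (\ref{small}). This contradicts (\ref{quasi}).
\end{proof}

\medskip

\begin{proof}[Proof of Corollary \ref{chain} and Theorem \ref{T}]
Consider an affine isometric action $g\cdot\zeta=\pi(g)\zeta+b(g)$ such that $\pi$ has a hereditary gap. We first show that $H_{0}$ has a fixed point. If $(G,H_{0})$ has property (T), this is Delorme's theorem. Otherwise the centralizer of $H_{0}$ is non-amenable. It then contains a finite set $F$ such that, for some $\varepsilon>0$ and all $\zeta$,
\[
\max_{g\in F}\Vert\pi(g)\zeta-\zeta\Vert\geq\varepsilon\Vert\zeta\Vert.
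\]
For $h\in H_{0}$ and $g\in F$, the identity $b(gh)=b(hg)$ gives $(\pi(g)-1)b(h)=(\pi(h)-1)b(g)$. Therefore $\Vert b(h)\Vert\leq\frac{2}{\varepsilon}\max_{g\in F}\Vert b(g)\Vert$. So $H_{0}$ has a bounded orbit, and it fixes the circumcenter of that orbit.

Let $\zeta_{0}$ be fixed by $H_{0}$. A non-amenable subgroup has at most one fixed point, since the difference of two is a $\pi$-invariant vector. If $H_{i}$ fixes $\zeta_{0}$, then $gH_{i}g^{-1}\cap H_{i}$ fixes both $\zeta_{0}$ and $g\cdot\zeta_{0}$. When this intersection is non-amenable, we conclude that $g\cdot\zeta_{0}=\zeta_{0}$. By induction $G$ fixes $\zeta_{0}$, and Theorem \ref{main} applies. For Theorem \ref{T} take $H_{0}=G$.
\end{proof}

\section{Sectors in CAT(0) spaces}

\label{sectors}An $\ell^{p}$ gap is a statement about real cochains, whereas Proposition \ref{alt} involves cochains twisted by a local system. The next lemma passes from one to the other.

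\begin{lemma}
\label{local}Let $\Gamma$ have an $\ell^{p}$ gap and let $\mathcal{Z}$ be a family of local systems over $V_{a}$. Suppose there is some $k$ with the following property. For every $L$ there are sets $U_{1},...,U_{k}\subset V_{a}$ such that every $Z\in\mathcal{Z}$ is trivial over each $U_{i}$, and all but finitely many balls of radius $L$ are contained in some $U_{i}$. Then (I) of Proposition \ref{alt} holds.
\end{lemma}

\begin{proof}
Suppose that (II) holds. Fix a large integer $L$, and take the sets $U_{i}$ for the radius $2L+2$. Take $N>2L+3$ so large that $B(x,2L+2)$ lies in some $U_{i}$ whenever $|x|\geq N$. Let $Z,t,f,m$ be given by (II). Below, $C_{1},C_{2},...$ are constants depending only on $\Gamma$, $p$ and $k$.

Put $r:=t+2L+3$ and $K_{i}:=\{x\in V_{r}:B(x,2L+2)\subset U_{i}\}$, so that the sets $K_{i}$ cover $V_{r}$. With $d_{i}$ the distance to $K_{i}$, define
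\[
\alpha_{i}:=\left(  1-\frac{d_{i}}{L}\right)  _{+},\qquad\varphi_{i}:=\frac{\alpha_{i}}{\max\{1,\sum_{j}\alpha_{j}\}},\qquad\beta_{i}:=\min\left\{  1,\left(  2-\frac{d_{i}}{L}\right)  _{+}\right\}  .
\]
(These are zero if $K_{i}$ is empty.) The functions $\varphi_{i}$ and $\beta_{i}$ are $\frac{k+1}{L}$-Lipschitz. The sum of the $\varphi_{i}$ is at most $1$ everywhere and is equal to $1$ on $V_{r}$. Every edge or triangle that meets the support of $\beta_{i}$ lies in $U_{i}\cap V_{t+1}$, and $\beta_{i}=1$ at both ends of every edge that meets the support of $\varphi_{i}$. For a function $h$ on vertices, write $\overline{h}(x,y):=\frac{1}{2}(h(x)+h(y))$.

Trivialize $Z$ over $U_{i}$, with fiber $F_{i}$. Then $c_{i}:=\overline{\varphi_{i}}\,\delta f$, extended by zero, is a finitely supported $1$-cochain on $\Gamma$ with values in $\mathbb{R}[F_{i}]$. It satisfies $\Vert c_{i}\Vert_{p}\leq m^{1/p}$. On a triangle in $U_{i}$ we have $\delta\delta f=0$, and the values of $\overline{\varphi_{i}}$ on the three sides differ by at most $\frac{k+1}{L}$. Since each edge lies in at most $D$ triangles,
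\[
\Vert\delta c_{i}\Vert_{p}\leq C_{1}L^{-1}m^{1/p}.
\]
Apply (\ref{gap1}) to each of the finitely many non-zero coordinates of $c_{i}$ and sum the $p$th powers. Since $m>0$, we obtain a finitely supported $u_{i}:V\rightarrow\mathbb{R}[F_{i}]$ with
\[
\Vert c_{i}-\delta u_{i}\Vert_{p}\leq C_{2}L^{-1}m^{1/p}.
\]
Applying (\ref{gap0}) to each coordinate gives $\Vert u_{i}\Vert_{p}\leq C\Vert\delta u_{i}\Vert_{p}\leq C_{3}m^{1/p}$. Now $\overline{\beta_{i}}\,c_{i}=c_{i}$, and so
\[
c_{i}-\delta(\beta_{i}u_{i})=\overline{\beta_{i}}\,(c_{i}-\delta u_{i})-(\delta\beta_{i})\,\overline{u_{i}}.
\]
The right side has norm at most $C_{4}L^{-1}m^{1/p}$.

Through the trivialization, each $\beta_{i}u_{i}$ is a field of $Z$ with finite support in $V_{t+1}$. The field $v:=f-\sum_{i}\beta_{i}u_{i}$ satisfies
\[
\delta v=\Big(1-\sum_{i}\overline{\varphi_{i}}\Big)\delta f+\sum_{i}\left(  c_{i}-\delta(\beta_{i}u_{i})\right)  .
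\]
The first term vanishes on edges $(x,y)$ with $|x|>r$, and $r<t+N$. By (\ref{thin}),
\[
E_{t}(v)^{1/p}\leq\left(  N^{-1/p}+kC_{4}L^{-1}\right)  m^{1/p}.
\]
For large $L$ this contradicts (\ref{quasi}).
\end{proof}

\medskip

\begin{proof}[Proof of Theorem \ref{gap}]
Let $j:V\rightarrow X$ be a quasi-isometry. Choose $\kappa$ so that $j$ is $\kappa$-Lipschitz and every point of $X$ is within $\kappa$ of $j(V)$. Fix $R$, and choose $R_{1}$ with $\{\rho\geq R_{1}\}\subset Y_{R}$. Choose $a$ so that $\rho(jx)>R_{1}+\kappa$ for all $x\in V_{a}$. A connected covering $q:Z\rightarrow Y_{R}$ gives a local system over $V_{a}$, with fibers $q^{-1}(jx)$ and with $T_{xy}$ defined by lifting the geodesic $[jy,jx]$. Let $\mathcal{Z}$ be the family of these local systems.

We check the hypothesis of Lemma \ref{local}. Put $r:=R_{1}+\kappa+2$, and let $P$ be the nearest point projection onto the closed ball of radius $r$ about $x_{0}$. Choose $y_{1},...,y_{k}\in\Sigma(r)$ such that every point of $\Sigma(r)$ is within $1$ of some $y_{i}$, and define the sectors
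\[
U_{i}:=\{x\in V_{a}:\rho(jx)>r\text{ and }d(P(jx),y_{i})<2\}.
\]
Let $x\in U_{i}$. By convexity of the metric, $[y_{i},jx]$ stays within $2$ of the radial segment $[P(jx),jx]$, and so it lies in $\{\rho\geq R_{1}+\kappa\}$. Identify $q^{-1}(jx)$ with $q^{-1}(y_{i})$ by lifting this geodesic. If $x^{\prime}\in U_{i}$ is adjacent to $x$, the geodesics from $y_{i}$ to the points of $[jx,jx^{\prime}]$ stay within $\kappa$ of $[y_{i},jx]$, hence in $Y_{R}$. So these identifications trivialize the local system over $U_{i}$.

If $\rho(y),\rho(y^{\prime})\geq\tau\geq r$, then
\[
d(Py,Py^{\prime})\leq\frac{r}{\tau}\,d(y,y^{\prime}).
\]
Indeed, the projection onto the ball of radius $\tau$ is $1$-Lipschitz, and by convexity $P$ is $\frac{r}{\tau}$-Lipschitz on $\Sigma(\tau)$. It follows that for each $L$, every ball $B(x,L)$ with $|x|$ sufficiently large lies in some $U_{i}$. By Lemma \ref{local}, (I) holds with some radius $b$.

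It remains to return from the graph to $X$. Choose $\kappa^{\prime}>\kappa+1$ such that, for every $y\in X$, any two vertices with images in $B(y,\kappa+1)$ are joined by an edge path whose vertices have images in $B(y,\kappa^{\prime})$. Choose $R^{\prime}\geq R$ so large that, when $\rho(y)>R^{\prime}$, the ball $B(y,\kappa^{\prime})$ lies in $Y_{R}$ and its preimage under $j$ lies in $V_{b}$. Note that $R^{\prime}$ does not depend on the covering.

Let $\sigma$ be a section of $q$ defined near infinity. Then $\sigma\circ j$ is flat near infinity, so it agrees near infinity with a flat section $\sigma_{1}$ over $V_{b}$. For $y\in Y_{R^{\prime}}$, choose a vertex $x$ with $d(jx,y)<\kappa+1$, and let $\sigma^{\prime}(y)$ be the endpoint of the lift of $[jx,y]$ starting at $\sigma_{1}(x)$. The ball $B(y,\kappa^{\prime})$ is convex, hence evenly covered, and $\sigma_{1}$ is flat. Therefore $\sigma^{\prime}(y)$ does not depend on the choice of $x$. Since the same $x$ serves for all points close to $y$, $\sigma^{\prime}$ is continuous. It agrees with $\sigma$ near infinity, and Lemma \ref{cover} completes the proof.
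\end{proof}

\begin{remark}
Curvature was used mainly to produce the sets $U_{i}$, and finite asymptotic dimension produces them as well. Let $G$ be one-ended and finitely presented, of asymptotic dimension less than $k$, and let $\Gamma$ and $\mathcal{Z}$ be as in the proof of Theorem \ref{main}. For each $L$ there are $k$ subsets of $G$, each a union of uniformly bounded and mutually non-adjacent pieces, such that every ball of radius $L$ lies in one of them. After discarding finitely many pieces, Step 1 of that proof shows that every $Z\in\mathcal{Z}$ is trivial over each of these sets. By Lemmas \ref{local} and \ref{cover}, if $\Gamma$ has an $\ell^{p}$ gap for some $p$ then $G$ is semistable at infinity.
\end{remark}

\end{document}
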